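\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\square$}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\Lh}{\mathfrak h}
\newcommand{\Ls}{\mathfrak s}
\newcommand{\Lt}{\mathfrak t}
\newcommand{\SU}[1]{\mathsf{SU}(#1)}
\newcommand{\U}[1]{\mathsf{U}(#1)}
\newcommand{\SP}[1]{\mathsf{Sp}(#1)}
\newcommand{\SO}[1]{\mathsf{SO}(#1)}
\newcommand{\Spin}[1]{\mathsf{Spin}(#1)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hq}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\cB}{\mathsf B}
\newcommand{\St}{\mathrm{St}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nsf}{nsf}
\numberwithin{equation}{section}

\title[Boundary in the orbit space and cohomology]{Boundary in the orbit space and\\ the cohomology of positively curved manifolds}
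\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 57S15, 53C21}

\begin{document}

\begin{abstract}
We prove that, above a universal dimension, a closed simply-connected positively curved manifold has the integral cohomology ring of a rank one symmetric space whenever some compact connected Lie group acts on it isometrically with non-empty boundary in the orbit space. Nothing further is assumed about the group. In particular, a non-trivial principal isotropy group is enough. One of the tools is a connectedness lemma for complements of orbit strata.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General observations}

Let a compact Lie group $G$ act by isometries on a closed Riemannian manifold $M$, and write $X=M/G$. A \emph{face} of $X$ is the closure of a connected stratum of codimension one, and the \emph{boundary} $\partial X$ is the union of the faces. In positive curvature the distance to a face is strictly concave, so the presence of boundary is a strong condition.

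Several recognition theorems deal with special actions that have boundary. Grove and Searle classified the fixed point homogeneous ones~\cite{GS2}, Grove and Kim those of fixed point cohomogeneity one~\cite{GK}, and Fang, Grove and Thorbergsson the polar ones of cohomogeneity at least two~\cite{FGT}. Wilking showed that a non-trivial principal isotropy group produces boundary. If this group contains a simple subgroup of rank at least two and $M$ is simply-connected of dimension at least $235$, he determined the integral cohomology ring of~$M$~\cite{Wi2}.

Gorodski, Kollross and Wilking~\cite{GKW} took up the hypothesis $\partial X\neq\varnothing$ by itself. They proved that it forces a normal subgroup of positive dimension to have fixed points, once $\dim M$ is large compared with $\dim G$. Their work leaves open what the hypothesis says about the manifold. We settle this at the level of integral cohomology in all large dimensions.

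\subsection{The topology of the manifold}

Call a closed simply-connected $n$-manifold \emph{standard} if its integral cohomology ring is that of $S^n$, $\C P^{n/2}$ or $\Hq P^{n/4}$.

\begin{thm}\label{main}
There is a universal constant $n_0$ with the following property. Let $M$ be a closed simply-connected Riemannian manifold of positive sectional curvature and dimension $n\geq n_0$. If a compact connected Lie group acts isometrically on $M$ and the orbit space has non-empty boundary, then $M$ is standard.
\end{thm}

Thus $M$ is homeomorphic to a sphere, or homotopy equivalent to a complex projective space, or has the cohomology ring of a quaternionic projective space. We do not determine the homotopy type in the last case. The constant $n_0$ comes from an argument by contradiction and is not computed. It is at least $25$, as shown by the action of $\Spin9$ on the flag manifold $\mathsf F_4/\Spin8$.

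The first consequence removes, for large $n$, the condition on the principal isotropy group from Wilking's theorem. That group may now be Abelian or finite.

\begin{cor}\label{principal}
Let $M$ be closed, simply-connected and positively curved, with $n\geq n_0$. If a compact connected Lie group acts effectively and isometrically on $M$ with non-trivial principal isotropy group, then $M$ is standard. In particular, $M$ is standard if its isometry group has dimension at least~$n$.
\end{cor}

The last statement may be compared with the bound $2n-6$ in~\cite{Wi2}, which gives the tangential homotopy type. The second consequence restricts the Killing fields of any new high-dimensional example with non-standard cohomology.

\begin{cor}\label{killing}
Let $M$ be closed, simply-connected and positively curved, with $n\geq n_0$, and let $G$ be the identity component of its isometry group. If $M$ is not standard, then the zero set of every Killing field $\xi\neq0$ has codimension at least $\dim\mathrm{Ad}_G\,\xi+4$.
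\end{cor}

\subsection{Dimension estimate}

Two steps toward Theorem~\ref{main} have explicit constants. In the first, the group may be disconnected.

\begin{thm}\label{fixed}
Let a compact Lie group $G$ act isometrically on a closed simply-connected positively curved $n$-manifold $M$, with $\partial(M/G)\neq\varnothing$. If $M^G$ has a component of codimension $k$ and $n\geq6k+6$, then $M$ is standard.
\end{thm}

Together with the main result of~\cite{GKW}, this gives the following estimate. Here $G_{ss}$ is the commutator subgroup; the center of $G$ does not enter.

\begin{thm}\label{estimate}
Let a compact connected Lie group $G$ act isometrically on a closed simply-connected positively curved $n$-manifold $M$, with $\partial(M/G)\neq\varnothing$. If
\[ n\geq12\dim G_{ss}+84\rk G_{ss}+24, \]
then $M$ is standard.
\end{thm}

\subsection{Multiaxial actions}

Some actions with boundary are out of reach of these two theorems, for example that of $\SO d$ on the unit sphere of $(d-1)\R^d$. Let $(G_d,\K,r)$ be one of
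\[ (\SO d,\R,2),\quad(\SU d,\C,2),\quad(\U d,\C,1),\quad(\SP d,\Hq,1). \]

\begin{thm}\label{multi}
There is a universal constant $n_1$ with the following property. Let $G_d$, $d\geq10$, act isometrically on a closed simply-connected positively curved manifold $M$ of dimension $n\geq n_1$. Suppose the block subgroup $G_{10}$ has a fixed point component whose normal representation is the sum of $k$ copies of $\K^{10}$, where $1\leq k\leq d-r+1$ and $k^2\leq4n$. Then $M$ is standard.
\end{thm}

For smaller $k$ the principal isotropy group contains a block subgroup, and Wilking's chain construction~\cite{Wi2} gives a stronger conclusion. What is new here is the last few values of $k$, where the principal isotropy group is small or trivial.

\subsection{Outline of proof of Theorem~\ref{main}}

The part $U$ of $M$ lying over $X\setminus\partial X$ retracts onto one orbit. If $B$ is a fixed point component of small codimension, we show that the homology of $U$ is carried, in a large range of degrees, by its intersection with a tube around $B$. That intersection fibers over $B$, and the fiber again retracts onto an orbit. Comparing the two orbits identifies the cohomology of $B$ with that of a classifying space, which proves Theorem~\ref{fixed}. In Theorem~\ref{multi} a classifying space appears in a different way, as a quotient of a space with the cohomology of~$M$.

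For a general action, the boundary provides a Killing field whose zero set has small codimension relative to its adjoint orbit. We pass to submanifolds on which no simple factor has a large fixed point set. Then only boundedly many simple factors have dimension comparable to $n$. Their weights are nearly invariant under the Weyl group, by a theorem of Kennard, Wiemeler and Wilking. Counting these weights leads back to the three theorems above.

\subsection{Examples}

Let $\SO3$ act on $\C P^m=P(\C^3\oplus\C^{m-2})$. Then $B=\C P^{m-3}$, and the complement of the boundary in the normal space $2\R^3$ retracts onto a free orbit. The set $U$ retracts onto a conic $\SO3/\SO2$, and our argument recognizes $B$ as an approximation of~$\cB\SO2$.

To see why submanifolds are needed, let $\SP1^m$ act on the unit sphere of $\Hq^m$ by $x_i\mapsto g_ix_ig_{i+1}^{-1}$, with cyclic indices. This action has boundary, but no proper connected normal subgroup does. On the fixed point set of the first factor, the second factor is fixed point homogeneous.

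\subsection{Structure of the paper}

Section~\ref{prelim} collects known results. The connectedness lemma for strata is proved in section~\ref{strata} and applied in section~\ref{pf-fixed} to Theorems~\ref{fixed} and~\ref{estimate}. Section~\ref{pf-multi} treats multiaxial actions. Sections~\ref{excess} and~\ref{weyl} prepare the proof of Theorem~\ref{main}, which occupies section~\ref{pf-main}. The corollaries are deduced in section~\ref{appl}.

\section{Preliminaries}\label{prelim}

Unless stated otherwise, $M$ is a closed simply-connected positively curved $n$-manifold, groups are compact, and actions are isometric. Coefficients are integral, cohomology is \v Cech cohomology, and $Y_{hG}$ is the Borel construction. An action or representation \emph{has boundary} if its orbit space does. A point lies over $\partial X$ exactly when its slice representation has boundary. It is \emph{important} if it lies over a stratum of codimension one. In that case its isotropy group is transitive on the unit sphere $S^a$ of the non-trivial part of the slice.

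We use the following results.
\begin{enumerate}
\item[(F1)] Let $N_1,N_2\subset M$ be closed totally geodesic submanifolds of codimensions $k_1\leq k_2$. Then $N_i\to M$ is $(n-2k_i+1)$-connected. If $k_1+k_2\leq n$, then $N_1\cap N_2\neq\varnothing$ and $N_1\cap N_2\to N_2$ is $(n-k_1-k_2)$-connected (\cite{Fr}, \cite[Theorem~2.1]{Wi1}).
\item[(F2)] If $N^{m-\kappa}\to P^m$ is an $(m-\kappa)$-connected inclusion of closed oriented manifolds, there is $z\in H^\kappa(P)$ such that multiplication by $z$ on $H^i(P)$ is surjective for $0\leq i<m-\kappa$ and injective for $0<i\leq m-\kappa$. The same holds with field coefficients~\cite[Lemma~2.2]{Wi1}.
\item[(F3)] A torus acting on a closed positively curved manifold has an orbit of dimension at most one, and a fixed point if the dimension is even (Berger, Sugahara; see~\cite{GS1}).
\item[(F4)] An effective non-transitive action on $M$ with non-trivial principal isotropy group has boundary~\cite[Lemma~3.1]{Wi2}. Passing to the unit sphere gives the same for faithful representations.
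\item[(F5)] For a connected group acting on a simply-connected manifold, $a\geq1$ at all important points~\cite[Lemma~3.6]{GL}.
\item[(F6)] If $M$ is homogeneous and $n>24$, then $M$ is standard (see~\cite{WZ}).
\item[(F7)] Every fixed point component of an almost effective $T^5$-action on $M$ has the rational cohomology of a sphere or of a complex or quaternionic projective space~\cite[Theorem~A]{KWW}. For tori of smaller rank see~\cite{Ni,NW}.
\end{enumerate}

A connected group is topologically generated by two maximal tori, and a maximal torus of a simple group $G$ by $\rk G$ conjugates of any circle. Hence (F1) yields:
\begin{enumerate}
\item[(F8)] If a maximal torus of a connected group $G$ has a fixed point component of codimension $t\leq n/2$, then $G$ has one of codimension at most $2t$. If $G$ is simple and a circle in $G$ has a fixed point component of codimension $t$, where $2t\rk G\leq n$, then $G$ has one of codimension at most $2t\rk G$.
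\end{enumerate}

The next lemma is Wilking's soul orbit theorem~\cite[Theorem~4.1]{Wi2}, stated for several faces at once.

\begin{lem}\label{soul}
Let $Z\subset M$ be the preimage of a non-empty union of faces. Then $M\setminus Z$ admits an equivariant deformation retraction onto an orbit. The same holds for the complement of the preimage of the boundary in a representation with boundary.
\end{lem}

\Pf This is clear if $\dim X=1$. Otherwise the distance $d_Z$ is strictly concave on $X$, being a minimum of distances to faces. It is therefore maximal on a single orbit $O$. At a point outside $Z\cup O$, concavity shows that every minimal geodesic to $O$ makes an obtuse angle with every minimal geodesic to $Z$. So there is an invariant vector field on $M\setminus(Z\cup O)$ which increases $d_Z$ and equals $-\nabla d_O$ near $O$. Its flow gives the retraction. For a representation, split off the trivial part and use the unit sphere; if the action on that sphere is transitive, the claim is obvious. \EPf

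\begin{lem}\label{recognition}
Let $n\geq12$. Then $M$ is standard in each of the following cases.
\begin{enumerate}
\item[(a)] In degrees at most $n/2+2$, the ring $H^*(M)$ agrees with $\Z$ or with $\Z[x]$, where $\deg x\in\{2,4\}$.
\item[(b)] $M$ has a standard totally geodesic submanifold of codimension at most $n/8$.
\end{enumerate}
\end{lem}

\Pf In case (a), Poincar\'e duality shows that $H^*(M)$ is free and determines its ranks. This settles the case of $\Z$. Otherwise choose a multiple $j$ of $\deg x$ with $|j-n/2|\leq2$. The pairing between $H^j$ and $H^{n-j}$ is perfect, so a power of $x$ generates $H^n$. Then all lower powers are generators as well. Case (b) reduces to (a) by (F1). \EPf

\section{A connectedness lemma for orbit strata}\label{strata}

Let $B$ be a component of $M^G$ of codimension $k\geq1$, with $n\geq3k$, and let $D$ be an invariant open tubular neighborhood of $B$. Principal orbits occur in the normal spheres of $B$, so all orbits have dimension at most $k-1$.

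For a closed subgroup $J$, let $M(J)$ be the component of $M^J$ containing $B$. By (F1), the inclusion $B\to M(J)$ is $(n-2k+1)$-connected, $M(J)$ is simply-connected, and all other components of $M^J$ have dimension at most $k-1$.

The following proposition is in the spirit of the Lefschetz theorems for open varieties~\cite{HL} and of isovariant homotopy theory~\cite{DS}.

\begin{prop}\label{lefschetz}
Let $A\subset M$ be a closed invariant union of components of orbit type strata. Then, for every closed subgroup $J$,
\[ H_i\big(M(J)\setminus A,\ (M(J)\cap D)\setminus A\big)=0\qquad\text{for }i\leq n-3k. \]
\end{prop}

\Pf Put $q=n-3k$. Call a submanifold $Y\subset M$ \emph{good} if $H_i(Y,Y\cap D;o_Y)=0$ for $i\leq q$, where $o_Y$ is the orientation system. Since $M(J)\cap D$ retracts onto $B$, the manifold $M(J)$ is good.

Let $\Sigma$ be a closed submanifold of $Y$ of codimension $c\geq1$. Excision and the Thom isomorphism give an exact sequence, with orientation coefficients,
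\[ H_{i+1-c}(\Sigma,\Sigma\cap D)\to H_i\big(Y\setminus\Sigma,(Y\setminus\Sigma)\cap D\big)\to H_i(Y,Y\cap D). \]
So if $Y$ is good, then $Y\setminus\Sigma$ is good provided that each component of $\Sigma$ is good or has codimension at least $q+2$. Discarding components of $Y$ also preserves goodness.

We argue by induction on $\dim M(J)$. Remove $A$ from $M(J)$ one orbit type at a time, starting with the largest isotropy groups. Each step removes a closed submanifold. It remains to check the condition above for a component $\Sigma$ of positive codimension. Take $x\in\Sigma$ and put $J'=G_x\supset J$.

Suppose $x\notin M(J')$. Near $x$, the orbit type of $x$ is swept out by a component of $M^{J'}$ of dimension at most $k-1$. Hence $\dim\Sigma\leq2k-2$, and the codimension of $\Sigma$ is at least $(n-k)-(2k-2)=q+2$.

Suppose $x\in M(J')$.Let $P\subset M(J')$ be the open set of points with isotropy group exactly $J'$. We have $\dim M(J')\leq\dim\Sigma<\dim M(J)$. So $P$ is good, by the inductive hypothesis applied to the union of the orbit types with larger isotropy. The group $W=N_G(J')/J'$ acts freely on $P$, and $\Sigma$ is a component of
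\[ P\times_WY,\qquad Y=(G/J')^J. \]
The orientation system of this manifold pulls back to $o_Y$ on $P\times Y$. By the K\"unneth formula, the pair $(P,P\cap D)\times Y$ has no homology with these coefficients in degrees at most $q$. The Serre spectral sequence of its Borel fibration over $\cB W$ gives the same for the quotient pair. So $\Sigma$ is good. \EPf

\section{Proofs of Theorems~\ref{fixed} and~\ref{estimate}}\label{pf-fixed}

\subsection{Proof of Theorem~\ref{fixed}}

Keep the notation of section~\ref{strata}, with $q=n-3k$. Let $Z$ be the preimage of $\partial X$, let $U=M\setminus Z$, and let $V$ be the normal representation of $B$.

We first note that $V$ has boundary. Let $p$ be important and $J=G_p$. The component of $M^J$ through $p$ has dimension at least $\dim X-1\geq n-k$, so it is $M(J)$. By Proposition~\ref{lefschetz} in degree zero, $p$ is joined to $D$ through points with isotropy group $J$. Hence $Z$ meets $D$, which is locally a product of $B$ and $V$.

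By Lemma~\ref{soul}, $U$ retracts equivariantly onto an orbit $O$. Also $U\cap D\to B$ is a bundle whose fiber retracts equivariantly onto an orbit $G/L$. Put $W=N_G(L)/L$. Since $(G/L)^L=W$, the projection $((U\cap D)^L)_{hW}\to B$ has contractible fibers. We obtain a map
\[ f\colon B\simeq\big((U\cap D)^L\big)_{hW}\longrightarrow\big(U\cap M(L)\big)_{hW}\simeq\big(O\cap M(L)\big)_{hW}. \]
By Proposition~\ref{lefschetz}, $f^*$ is an isomorphism in degrees less than $q$. The $W$-orbits in $O^L$ are open and the target of $f$ is connected. So $O\cap M(L)$ is a single orbit $W/\Gamma$, where $\Gamma$ is the isotropy group of a point $s$. Thus the target of $f$ is $\cB\Gamma$.

We claim that $\Gamma$ contains no $\Z_2^2$. Let $L'\supsetneq L$ be the preimage of a subgroup of order two in $\Gamma$. Then $(G/L)^{L'}$ is empty, and hence so is $(U\cap D)^{L'}$. By Proposition~\ref{lefschetz}, $U\cap M(L')=\varnothing$. The component of $M^{L'}$ through $s$ therefore has dimension at most $k-1$. For a subgroup $\Z_2^2\subset\Gamma$, the fixed spaces of its three involutions would span $T_sM(L)$. This would give $n-k\leq3(k-1)$, contrary to our assumption.

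It follows that the identity component $\Gamma^0$ is trivial, $S^1$ or $S^3$. Since $B$ is simply-connected, $f$ lifts to $\cB\Gamma^0$. The composite
\[ H^*(\cB\Gamma)\to H^*(\cB\Gamma^0)\to H^*(B) \]
is bijective in degrees less than $q$. If $\Gamma^0$ is trivial, $B$ has the cohomology of a point in these degrees. Otherwise the middle ring is $\Z[x]$ with $\deg x\in\{2,4\}$, and the group $H^{\deg x}(B)$ is a retract of $\Z$. If it vanishes, $B$ again has the cohomology of a point in these degrees. If it does not, $x$ lies in the image of the first map. That map is then onto, and $H^*(B)=\Z[x]$ in degrees less than~$q$.

By (F1), $M$ has the same cohomology as $B$ in degrees less than $q$. Since $q-1\geq n/2+2$, Lemma~\ref{recognition} finishes the proof. \EPf

\subsection{Proof of Theorem~\ref{estimate}}

We need the following part of~\cite[Theorem~1.6]{GKW}. For a compact connected group $N$ put
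\[ \gamma(N)=2\dim N_{ss}+8\rk N_{ss}+4\nsf N_{ss}+2\dim Z(N), \]
where $\nsf$ is the number of simple factors. \emph{If $N$ acts effectively, with boundary, on a closed simply-connected positively curved manifold of dimension greater than $\gamma(N)$, then some closed connected normal subgroup of $N$ has a fixed point at which its isotropy representation has boundary.}

We may assume $G$ is effective. Let $K$ be the isotropy group of an important point $p$, and put $G'=G_{ss}K^0$. By (F5), $K^0$ is transitive on $S^a$, and it acts trivially on $\Lg/\Lg'$. So $p$ is important for $G'$. The group $K\cap Z(G)$ acts freely on $S^a$, so its dimension is at most one. Hence $\dim Z(G')\leq\rk K\leq\rk G_{ss}+1$, and
\[ \gamma(G')\leq\gamma:=2\dim G_{ss}+14\rk G_{ss}+2. \]

As $n>\gamma$, some closed connected normal subgroup $N$ of $G'$ has a fixed point at which its isotropy representation has boundary. Choose $N$ of least dimension, and let $V$ be the non-trivial part of that representation. Note that $\gamma(N)\leq\gamma$.

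Suppose $\dim V>\gamma+1$. Then $N$ is not transitive on the unit sphere $S(V)$, so its action there has boundary. The quoted theorem gives a connected normal subgroup $N'$ of $N$ with a fixed point in $S(V)$, such that $V/N'$ has boundary. Then $N'\neq N$, and $N'$ is normal in $G'$, which contradicts minimality. So $\dim V\leq\gamma+1$. Since $n\geq6\gamma+12$, Theorem~\ref{fixed} applies to~$N$. \EPf

\section{Multiaxial actions}\label{pf-multi}

In this section we prove Theorem~\ref{multi}. Put $G=G_d$ and $u=\dim_\R\K$. For a subspace $E\subset\K^d$, let $G(E)$ be the subgroup fixing $E^\perp$ pointwise. It is trivial if $\dim E<r$, and transitive on the unit sphere of $E$ otherwise. The theorem also covers $\Spin d$: its central element $-1$ acts trivially on the given normal representation, hence on $M$.

\subsection{The isotropy blocks}

For $r\leq\dim E\leq10$, the group $G(E)$ has a fixed point component $M(E)$ with normal representation $kE$. Its codimension is $O(\sqrt n)$, so (F1) shows that it is the only such component. If $\dim E=\dim E'=r$, then
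\[ M(E)\cap M(E')=M(E+E'). \]
Indeed, the left side is connected by (F1), and it contains the right side with the same tangent spaces.

Given $x\in M$, let $E_x$ be the union of all $r$-dimensional $E$ with $x\in M(E)$, or zero if there is none. By the last identity, $E_x$ is a subspace, and $x\in M(E)$ for every $r$-dimensional $E\subset E_x$. The map $x\mapsto E_x$ is equivariant and upper semicontinuous. The group $G(E_x)$ fixes $x$. It acts on $T_xM$ as $kE_x$ plus a trivial summand, since this holds for its blocks of size at most ten, and these detect the weights. So the multiaxial local structure of~\cite{DH} is present at every point.

For $a\geq r$ put $M_a=\{x:\K^a\subset E_x\}$. By (F1) and induction, as long as $uka\leq n/10$, this is a connected totally geodesic submanifold of codimension $uka$. The condition holds for $a\leq k/160$, because $k^2\leq4n$.

We now restrict to a block subgroup and assume $d=k+r-1$. The orbit space of $(G_d,k\K^d)$ is then the cone of positive semidefinite Hermitian $k\times k$ matrices, so it has boundary. If $k$ is bounded by a universal constant, Theorem~\ref{fixed} applies for large $n$. We may therefore assume that $k$ is as large as we like. Fix a small universal $\delta>0$ and put $q=\lfloor\delta k^2\rfloor\leq n/2$.

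For $r\leq b\leq d$, let $U_b=\{x:\dim(E_x\cap\K^b)<r\}$.

\begin{lem}\label{vanishing}
$H^i_c(U_b)=0$ for $i<q$.
\end{lem}

\Pf For $a\geq r$, $c\geq1$ and $a+c\leq d$, let
\[ Y(a,c)=\{x:E_x\cap\K^{a+c}=\K^a\}, \]
and let $\lambda(a,c)$ be the least degree in which $H^*_c(Y(a,c))\neq0$. As $Y(a,1)=M_a\setminus M_{a+1}$, we have $\lambda(a,1)\geq n/2$ for $a+1\leq k/160$, by (F1).

The set $Y(a,c)\setminus Y(a,c+1)$ is closed in $Y(a,c)$. The map $x\mapsto E_x\cap\K^{a+c+1}$ makes it a bundle over the affine space $\K^c$ with fiber $Y(a+1,c)$. Hence
\[ \lambda(a,c+1)\geq\min\{\lambda(a,c),\ \lambda(a+1,c)+c\}. \]
By induction on $c$,
\[ \lambda(r,c)\geq\min_{0\leq j<c}\{\lambda(r+j,1)+j(j+1)/2\}\geq q. \]

Now $U_r=M\setminus M_r$ satisfies the claim by (F1). For $b>r$, the set $U_b\setminus U_{b-1}$ is empty, and $U_{b-1}\setminus U_b$ is closed in $U_{b-1}$. The map $x\mapsto E_x\cap\K^b$ makes the latter a bundle with fiber $Y(r,b-r)$, over the space of $r$-planes in $\K^b$ not contained in $\K^{b-1}$. So its compactly supported cohomology vanishes below degree $q$. The claim follows by induction on $b$. \EPf

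\subsection{Removing the other isotropy}

The following space is a topological substitute for the chains of~\cite{Wi2}. Fix $N$ much larger than $q+d$, and let $\St(E)$ be the manifold of linear isometric embeddings $E\to\K^N$. Let $\hat M$ be the quotient of $M\times\St(\K^d)$ by the relation
\[ (x,\phi)\sim(x,\phi')\quad\text{if}\quad\phi|_{E_x^\perp}=\phi'|_{E_x^\perp}. \]
The relation is closed by semicontinuity, so $\hat M$ is compact Hausdorff. The group $G$ acts by $g(x,\phi)=(gx,\phi g^{-1})$, and the isotropy group of $(x,\phi)$ is exactly $G(E_x)$. Write $\hat Y$ for the preimage of $Y\subset M$. The projection $\hat M\to M$ has highly connected fibers $\St(E_x^\perp)$. By the Vietoris--Begle theorem, it induces isomorphisms on $H^i$, and on $H^i_c$ of open sets, for $i\leq q$.

\begin{lem}\label{quotient}
The map $H^i(\hat M/G)\to H^i(\hat M)$ is bijective for $i<q$.
\end{lem}

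\Pf The group $G_{r-1}$ is trivial, so it suffices to treat the maps $\hat M/G_{b-1}\to\hat M/G_b$ for $r\leq b\leq d$. The fiber over the orbit of $(x,\phi)$ is the quotient of the unit sphere of $\K^b$ by $G(E_x\cap\K^b)$. It is a disc unless $x\in U_b$. Over $\hat U_b/G_b$ the map is an oriented sphere bundle. The Leray spectral sequence therefore gives an exact sequence
\[ H_c^{i-ub}(\hat U_b/G_b)\to H^i(\hat M/G_b)\to H^i(\hat M/G_{b-1})\to H_c^{i-ub+1}(\hat U_b/G_b). \]
The connected group $G_b$ acts freely on $\hat U_b$, so the lowest non-zero group $H_c^j(\hat U_b/G_b)$ injects into $H_c^j(\hat U_b)$. By Lemma~\ref{vanishing}, the outer terms vanish for $i<q$. \EPf

\medskip

Put $U=U_d$ and $Z=M\setminus U$. Let $x\in Z$, $E=E_x$ and $j=\dim E$. Since $G_x$ preserves $E$, the tangent space of the orbit contains exactly $d-j$ copies of $E$. So the slice $\nu$ at $x$, as a representation of $G(E)$, is $(j-r+1)E$ plus a trivial summand. For $y$ in a small slice we have $E_y\subset E$. Moreover $y\in U$ exactly when the $j-r+1$ vectors in $E$ given by $y$ are linearly independent. Taking Gram matrices, we see that
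\begin{equation}\label{gram}
\text{$G(E)$ acts freely on $\nu\cap U$, with contractible quotient.}
\end{equation}
The same description shows that important points are dense in $Z$. So $Z$ is the preimage of a union of faces, and $U$ retracts equivariantly onto an orbit $G/K$ by Lemma~\ref{soul}.

\begin{lem}\label{collar}
The map $H^i(\hat M/G)\to H^i(\hat U/G)$ is bijective for $i<q$.
\end{lem}

\Pf We compare the Leray sheaves of the two projections to $X$. Only the stalks at points $x\in Z$ need attention. With the notation above, $\Gamma=G_x/G(E)$ acts freely on $\St(E^\perp)$. The stalk for $\hat M/G$ is $H^*(\St(E^\perp)/\Gamma)$. The map $(y,\phi)\mapsto\phi|_{E^\perp}$ retracts $\hat\nu/G_x$ onto $\St(E^\perp)/\Gamma$. Its restriction to the part over $U$ is a fiber bundle
\[ \big((\nu\cap U)\times\St(\K^d)\big)/G_x\longrightarrow\St(E^\perp)/\Gamma. \]
The fiber is a bundle over $(\nu\cap U)/G(E)$ with highly connected Stiefel manifolds as fibers. By~(\ref{gram}), it is highly connected. So the stalks agree in all degrees that matter. \EPf

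\subsection{End of proof}

We have $\hat U/G\simeq\St(\K^d)/K$. The lemmas therefore give an isomorphism of rings
\begin{equation}\label{BK}
H^*(M)\cong H^*(\cB K)\qquad\text{in degrees less than }q.
\end{equation}

The group $K$ is connected. Indeed, the points with $\dim E_x=j\geq r$ form a submanifold of codimension $uj(j-r+1)\geq2$. Equality holds only if $j=r$ and $G(E_x)$ is a circle, and then the meridians are orbits of that circle. These meridians normally generate $\pi_1(U)$, and they lie in the kernel of the surjection $\pi_1(U)=\pi_1(G/K)\to\pi_0(K)$.

Two orthogonal $r$-planes give conjugates of $M_r$ of codimension $\kappa=urk$ that intersect transversally. By (F1) and (F2), there is a class $z\in H^\kappa(M_r)$ inducing periodicity, and (\ref{BK}) holds for $M_r$ as well. So $H^*(\cB K;\Q)/(z)$ vanishes in degrees $\kappa\leq i<q$. The polynomial generators of $H^*(\cB K;\Q)$ have degree $O(k)$, as does $z$, whereas $q=\lfloor\delta k^2\rfloor$. Hence every generator is nilpotent modulo $z$, and $\rk K\leq1$. The same argument with $\Z_2$-coefficients excludes $K=\SO3$, since $H^*(\cB\SO3;\Z_2)$ is polynomial on two generators.

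Thus $H^*(M_r)$ is $\Z$ or $\Z[x]$, with $\deg x\in\{2,4\}$, in degrees less than $q$. By periodicity this persists in all degrees less than $\dim M_r$. Now (F1) and Lemma~\ref{recognition} show that $M$ is standard. \EPf

\section{The excess of a Killing field}\label{excess}

In this section $G$ is connected and almost effective, with principal isotropy group $H$. For a representation $V$, let $\varrho_V(\xi)$ be the rank of the endomorphism given by $\xi$. If $\xi\in\Lg_x$ and $\nu$ is the slice representation at $x$, the \emph{excess} is
\[ e(\xi,x)=\varrho_{T_xM}(\xi)-\varrho_{\Lg}(\xi)=\varrho_\nu(\xi)-\varrho_{\Lg_x}(\xi). \]
It is even, and constant on components of the zero set of $\xi$. The first lemma needs no curvature or compactness assumption on $M$.

\begin{lem}\label{ex}
\begin{enumerate}
\item[(a)] Let $0\neq\xi\in\Lg_x$. If $e(\xi,x)<0$, then $\Lh$ is non-Abelian. If $e(\xi,x)=0$, then $\Lh$ is non-Abelian or a conjugate of $\Lh$ contains $\xi$. If $e(\xi,x)=2$, then $\Lh\neq0$ or the action has boundary.
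\item[(b)] If $\Lh\neq0$, every point is a zero of some $\xi\neq0$ of excess at most $0$. If $M$ is simply-connected, every point over $\partial X$ is a zero of some $\xi\neq0$ of excess at most~$2$.
\end{enumerate}
\end{lem}

\Pf (a) Move $x$ in its component of the zero set so that $K=G_x^0$ has least dimension. Then $\xi$ is invertible on the orthogonal complement $\nu'$ of $\nu^K$, and
\[ e:=e(\xi,x)\geq\dim\nu'-\dim K+\rk K. \]
If $\nu'=0$, then $K$ is the identity component of a principal isotropy group and $e=-\varrho_{\Lg_x}(\xi)$, which gives the claims. If $\nu'\neq0$, then
\[ \dim H\geq\dim K-\dim\nu'+1\geq\rk K+1-e. \]
For $e\leq0$ this gives $\dim H>\rk H$. If $e=2$ and $H$ is finite, equality holds, so $K$ is transitive on the unit sphere of $\nu'$.

(b) For the first claim, take $\xi$ in the isotropy algebra of a principal point of the slice. For the second, we may assume $H$ is finite. Take an important point $p$ of the slice. By (F5), $G_p^0$ covers $S^a$, so it is $S^1$ acting on $\R^2$ or $S^3$ acting on $\R^4$. Every non-zero $\xi\in\Lg_p$ has excess~$2$. \EPf

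\begin{lem}\label{gain}
Let $V$ be an almost faithful representation without boundary of a connected semisimple group $N$. Let $\xi=\xi_N+\xi'$, where $0\neq\xi_N\in\mathfrak n$ and $\xi'$ is a skew endomorphism commuting with $N$. Then $\varrho_V(\xi)\geq\varrho_{\mathfrak n}(\xi_N)+2$.
\end{lem}

\Pf Otherwise $e(\xi,0)\leq0$ for the closure $\hat N$ of $N\exp\R\xi'$ in $\SO V$. We apply Lemma~\ref{ex}(a). If the principal isotropy algebra of $\hat N$ is non-Abelian, then that of $N$ is non-zero. If a principal isotropy algebra contains $\xi$, then $N$ and $\hat N$ have the same orbits. In both cases $V/N$ has boundary by (F4). \EPf

\medskip

The comparison of trace forms in the next proof goes back to~\cite{AVE}.

\begin{lem}\label{trace}
If $\Lh$ is non-Abelian, there is $\theta\neq0$ of excess at most $2$ that lies in the sum of at most two simple ideals of $\Lg$.
\end{lem}

\Pf By (F3), choose $x$ with $\rk G_x\geq\rk G-1$. We may assume $H\subset G_x$. Write $Q_V(\xi)=-\mathrm{tr}_V\,\xi^2$. As a representation of $H$, the slice $\nu$ is $\Lg_x/\Lh$ plus a trivial summand. So $Q_\nu<Q_{\Lg_x}$ on the non-zero vectors of $[\Lh,\Lh]$. Both forms are $G_x$-invariant, hence $Q_\nu<Q_{\Lg_x}$ on some simple ideal $\Lg'$ of $\Lg_x$.

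Let $\theta$ be the coroot of the highest root of $\Lg'$. Then $Q_{\Lg_x}(\theta)=\varrho_{\Lg_x}(\theta)+6$. For every real representation $V$ of the corresponding $\SU2$, the number $Q_V(\theta)$ is divisible by $4$ and is at least $\varrho_V(\theta)$. Therefore
\[ \varrho_\nu(\theta)\leq Q_\nu(\theta)\leq Q_{\Lg_x}(\theta)-4=\varrho_{\Lg_x}(\theta)+2. \]
Finally, if $\Lg'$ projects non-trivially to $\ell$ simple ideals of $\Lg$, then $\rk G-\rk G_x\geq(\ell-1)\rk\Lg'$. So $\ell\leq2$. \EPf

\section{Weights and the Weyl group}\label{weyl}

Let $G$ be connected and almost effective, with maximal torus $T$. Let $p\in M$ have a $T$-orbit of dimension at most one, and of dimension zero if $n$ is even. Put $S=T_p^0$, and let $\Omega$ be the multiset of the $n$ weights of $\Ls$ on $T_pM\otimes\C$. The following lemma is a weak substitute for the Weyl group invariance of Hsiang's weight systems~\cite{Hs}.

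\begin{lem}\label{index}
Let $W'$ be generated by reflections in roots that vanish on a fixed $6$-dimensional subtorus of $T$. The elements of $W'$ preserving $S$ and $\Omega$ form a subgroup of index at most~$n$.
\end{lem}

\Pf The given subtorus contains a $5$-torus $S'\subset S$. Let $P$ be the component of $M^{S'}$ through $p$. It is described by (F7), and it is preserved by $T$ and by representatives of $W'$. Let $F$ be the component of $P^S$ through $p$. The stabilizer of the pair $(S,F)$ preserves $\Omega$. So it suffices to show that this pair has at most $n$ conjugates under $W'$.

If $S=T$, then $P^T$ has at most $\dim H^*(P;\Q)\leq n$ components. Otherwise $n$ is odd and $P$ is an odd-dimensional rational sphere, so the fixed point sets of subtori in $P$ are connected or empty. Borel's formula (see~\cite{Hs}) reads
\[ \dim P-\dim P^T=\sum_{S_1}(\dim P^{S_1}-\dim P^T), \]
where $S_1$ runs over the subtori of codimension one and $\dim\varnothing=-1$. Every conjugate of $S$ contributes at least $2$ to the sum. \EPf

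\medskip

Fix $0<c\leq1$, let $n$ be large, and assume for the rest of this section:
\begin{equation}\label{nolarge}
\text{no simple factor of $G$ has a fixed point component of codimension $<cn$.}
\end{equation}
The next proof uses a coding argument of the kind familiar from~\cite{Wi1,Ke}, applied to reflections.

\begin{lem}\label{few}
The number of simple factors of $G$ is $O(c^{-1}\log n)$.
\end{lem}

\Pf In each simple factor $G_j$ choose $m_j\geq\frac12\rk G_j$ pairwise orthogonal simple roots. Set six of the chosen roots aside. The reflections in the others generate an elementary Abelian $2$-group $W'$, to which Lemma~\ref{index} applies. After discarding at most $\log_2n$ further roots, the subgroup given by the lemma realizes all sign changes of the remaining coroots.

If $S\neq T$, a linear form with kernel $\Ls$ has at most two conjugates under this subgroup. It is therefore non-zero on at most one remaining coroot, which we also discard. The remaining coroots now lie in $\Ls$. A weight in $\Omega$ is non-zero on at most $\log_2n$ of them, since its orbit has at most $n$ elements.

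All but $O(\log n)$ factors have lost no root. For such a factor, let $t_j$ be the least value of $\varrho_{T_pM}$ on its chosen coroots. Then $\sum m_jt_j\leq n\log_2n$. On the other hand, $cn\leq2t_j\rk G_j\leq4m_jt_j$ by (F8) and~(\ref{nolarge}). \EPf

\medskip

Now consider any collection of simple factors $G_j$ of rank at least $n^{2/5}$. Each is locally $\SU{D_j}$, $\SO{D_j}$ or $\SP{D_j}$, with the usual coordinates $\epsilon_i$ on its maximal torus. A set $I$ of coordinates determines a \emph{block} $\SU{|I|}$, $\SO{2|I|}$ or $\SP{|I|}$, with maximal torus $T_I$. For a linear form on $\Lt_I$, its \emph{support} is the set of coordinates with non-zero coefficient. In the unitary case we first normalize the most frequent coefficient to be zero.

\begin{lem}\label{weights}
There are sets $I_j$, each omitting at most nine coordinates of $G_j$, with the following properties.
\begin{enumerate}
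\item[(a)] $T_{I_j}\subset S$, and $\Omega$ is invariant under the group $W_j$ generated by the even permutations of $I_j$ and, in the non-unitary case, the even sign changes of $I_j$.
\item[(b)] The supports of a weight in all the $I_j$ together contain at most two coordinates.
\item[(c)] Let $\omega_j$ be the number of pairs consisting of a weight and a coordinate of $I_j$ in its support. Then $\omega_j\geq cn/5$ and $\sum\omega_j\leq2n$. In particular, the collection has at most $10/c$ members.
\end{enumerate}
\end{lem}

\Pf Apply Lemma~\ref{index} to the Weyl group of the block of $G_j$ omitting seven coordinates. For large $m$, a subgroup of the alternating group $A_m$ of index less than $\binom m3$ contains the pointwise stabilizer of two letters~\cite[Theorem~5.2A]{DM}. This gives $I_j$ and the invariance under even permutations. In the non-unitary case, the even sign changes preserving $S$ and $\Omega$ form a permutation-invariant subgroup of index at most $n$, which must be the whole group.

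If $S\neq T$, the perfect group $W_j$ fixes a linear form with kernel $\Ls$. That form then vanishes on $\Lt_{I_j}$, which completes (a). A weight violating (b) would have more than $n$ conjugates under $\prod W_j$. This also gives $\sum\omega_j\leq2n$. Finally, the coroot of $\epsilon_i-\epsilon_{i'}$, for $i,i'\in I_j$, is non-zero on at most $2\omega_j/|I_j|$ weights. By (F8) and~(\ref{nolarge}), $cn\leq4\omega_j\rk G_j/|I_j|\leq5\omega_j$. \EPf

\section{Proof of the main result}\label{pf-main}

Suppose Theorem~\ref{main} fails. Then there is a sequence of non-standard manifolds $M$, with $n\to\infty$, carrying actions of connected groups with boundary. We suppress the index and pass to subsequences freely. The symbols $o$ and $O$ refer to $n\to\infty$.

Call a closed totally geodesic submanifold \emph{large} if its codimension is $o(n)$. Large submanifolds are simply-connected, non-standard by Lemma~\ref{recognition}, and inhomogeneous by (F6). So we may replace $M$ by one of them. By (F1), a fixed point set has at most one large component. By Lemma~\ref{ex} and (F4), an almost effective action of a connected group on a large submanifold has boundary exactly when some $\xi\neq0$ has excess at most~$2$.

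\subsection{Removing normal subgroups with large fixed point sets}

Say that an almost effective action has \emph{level $\ell$} if some $\xi\neq0$ has excess at most $\ell$. Consider an action of level $\ell\in\{2,0\}$, and replace $G$ by a minimal closed connected normal subgroup of that level. Then every $\xi\neq0$ of excess at most $\ell$ has a non-zero component in each simple factor.

Suppose some simple factor has a large fixed point component $B$. Let $N$ be the product of all simple factors acting trivially on $B$. By Theorem~\ref{fixed}, the normal representation $V$ of $N$ has no boundary.

There are $x\in B$ and $0\neq\xi\in\Lg_x$ with $e(\xi,x)\leq\ell$. For $\ell=0$ this follows from Lemma~\ref{ex}. For $\ell=2$ it follows from the same lemma once we know that $B$ meets the preimage of $\partial X$. If it did not, the retraction of Lemma~\ref{soul} would deform the closed $G$-invariant manifold $B$ within itself onto an orbit. Then $B$ would be homogeneous.

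By Lemma~\ref{gain}, $\xi$ has excess at most $\ell-2$ for the induced action on $B$. Moreover $\xi$ does not vanish identically on $B$. If it did, the closure of $N\exp\R\xi$ would fix $B$ and have boundary, contrary to Theorem~\ref{fixed}. So we obtain an action of level $\ell-2$ on $B$, with fewer simple factors.

Starting from level $2$, we repeat this step as long as it is possible. If level $-2$ is reached, Lemmas~\ref{ex} and~\ref{trace} give an action of level $2$ with at most two simple factors, and we start again. This time level $-2$ cannot be reached, because the excess is non-negative for a torus. We may therefore assume:
\begin{itemize}
\item condition~(\ref{nolarge}) holds for a fixed $c>0$;
\item some $\xi\neq0$ has excess at most $2$ along a component $P$ of its zero set, and $\xi$ has a non-zero component $\xi_j$ in every simple factor $G_j$.
\end{itemize}

\subsection{The big factors}

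Choose a maximal torus $T$ with $\xi\in\Lt$. By (F3), there is a point $p\in P$ as in section~\ref{weyl}, and $\xi\in\Ls$. By Lemmas~\ref{few} and~\ref{weights}(c), we can divide the simple factors into two classes. There are boundedly many \emph{big} factors $G_1,\dots,G_t$, each of dimension at least a fixed positive multiple of $n$. The other factors have total dimension $o(n)$.

Apply Lemma~\ref{weights} to the big factors. Every weight has the form $\chi+a\epsilon+b\epsilon'$, where $\epsilon,\epsilon'$ are coordinates from $\bigcup I_j$ and $\chi$ vanishes on all $\Lt_{I_j}$. Call a weight \emph{double for $G_j$} if its support consists of two coordinates of $I_j$. Put
\[ w_j^*=\begin{cases}2D_j&\text{for $\SU{D_j}$ and $\SO{D_j}$,}\\ 4D_j+4&\text{for $\SP{D_j}$.}\end{cases} \]
Note that $w_j^*|I_j|=(2+o(1))\dim G_j$.

\begin{lem}\label{double}
If $G_j$ has a double weight, then each pair in $I_j$ is the support of at least $4$ weights in the unitary case, and of at least $8$ otherwise. Hence every coordinate of $I_j$ lies in the support of at least $(2-o(1))w_j^*$ double weights.
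\end{lem}

\Pf Let $\mu$ be a double weight, and let $I\subset I_j$ consist of five coordinates including its support. The component through $p$ of the fixed point set of $(T_I\cap\ker\mu)^0$ is large. The torus $T_I$ acts on it as a circle, with a large fixed point component. The codimension of the latter is the number of weights that restrict to non-zero multiples of $\mu|_{\Lt_I}$. It is not $2$, since the action would then have boundary, contrary to Theorem~\ref{fixed}. So there are at least four such weights, all with the support of $\mu$. In the non-unitary case, a sign change gives four more. \EPf

\begin{lem}\label{single}
Suppose $G_j$ has no double weight. For each $i\neq j$ let $A_i\subset I_i$ be empty or satisfy $5\leq|A_i|\leq|I_i|/20$. Let $w$ be the number of weights whose support contains a given coordinate of $I_j$ and avoids all $A_i$. Then $w\geq w_j^*$.
\end{lem}

\Pf Let $M'$ be the component through $p$ of the fixed point set of $\prod T_{A_i}$. Its codimension is at most $n/10$, so it is non-standard. The group $G_j$ acts on it. The torus of a block on ten coordinates of $I_j$ has a fixed point component of codimension $O(\sqrt n)$ through $p$ in $M'$. By (F8), the block has one too, and it lies in that of the torus.

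The non-zero weights of its normal representation are therefore multiples of single coordinates. So this representation is a sum of $k$ standard ones. Here $w=4k$ in the symplectic case and $w=2k$ otherwise. Also $k\geq1$, because $w\geq\frac{19}{20}\omega_j/|I_j|>0$. If $w<w_j^*$, then $k\leq D_j-r+1$, in the notation of Theorem~\ref{multi}. From $w|I_j|\leq n$ we then get $k^2\leq4\dim M'$. That theorem makes $M'$ standard, a contradiction. \EPf

\medskip

Let $\omega_j^1$ be the number of weights whose whole support is one coordinate of $I_j$. We claim that
\begin{equation}\label{omega}
\omega_j\geq(2-o(1))\dim G_j+\big(\tfrac1{20}-o(1)\big)(\omega_j-\omega_j^1).
\end{equation}
If $G_j$ has a double weight, Lemma~\ref{double} gives $\omega_j\geq(4-o(1))\dim G_j$, which suffices. Otherwise take $|A_i|=\lfloor|I_i|/20\rfloor$ in Lemma~\ref{single} and sum over the coordinates of $I_j$. In particular, $\dim G_j=O(n)$.

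\subsection{The field $\xi$ has small support}

Evaluate a uniformly random coordinate of $I_j$ on the projection of $\xi$ to $\Lt_{I_j}$. In the non-unitary case, multiply it by a random sign. Let $\Delta_j$ be the probability that two independent samples differ. Counting roots gives
\[ \varrho_\Lg(\xi)=\sum_j\Delta_j\dim G_j+o(n). \]

Consider the $\prod W_j$-orbit of a weight. Suppose its support consists of one coordinate in $I_i$ and one in $I_j$, where $i=j$ is allowed. By the Cauchy--Schwarz inequality, the proportion of the orbit vanishing on $\xi$ is, up to $o(1)$, at most
\[ \sqrt{(1-\Delta_i)(1-\Delta_j)}\leq1-\tfrac12\Delta_i-\tfrac12\Delta_j. \]
If the support is a single coordinate in $I_j$, the proportion is at most
\[ \sqrt{1-\Delta_j}\leq1-\tfrac12\Delta_j-\tfrac18\Delta_j^2. \]
Summing over all weights and using~(\ref{omega}), we get
\begin{align*}
2\geq e(\xi,p)&\geq\sum_j\Big(\tfrac12\Delta_j(\omega_j-2\dim G_j)+\tfrac18\Delta_j^2\omega_j^1\Big)-o(n)\\
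&\geq\tfrac1{40}\sum_j\Delta_j^2\omega_j-o(n).
\end{align*}
Since $\omega_j\geq cn/5$, it follows that $\Delta_j\to0$. Thus $P$ is large. Moreover the support of $\xi_j$, among all coordinates of $G_j$, has size $s_j$ with $1\leq s_j=o(D_j)$.

\subsection{End of proof}

In each big factor choose a block $J_j$ containing the support of $\xi_j$, on $b_j$ coordinates, with $2s_j+10\leq b_j=o(D_j)$. Let $T_j$ be its maximal torus. Up to conjugation by the Weyl group, these blocks use only coordinates from the $I_j$. So $\prod T_j$ has a large fixed point component $B$, and its normal weights can be read off from $\Omega$. By (F8), $\prod J_j$ has a large fixed point component as well. It lies in $B$ and meets $P$ in some point~$x$.

Write $T_xM=V_1\oplus\dots\oplus V_t\oplus T_xB$, where $V_j$ is the sum of the weight spaces that are trivial for $T_1,\dots,T_{j-1}$ and non-trivial for $T_j$. Let $w_j$ be the number of weights of $V_j$ whose restriction to $T_j$ is supported on one given coordinate. By Lemmas~\ref{double} and~\ref{single}, $w_j\geq w_j^*$. The inequality is strict if $G_j$ has a double weight.

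The field $\xi$ is the sum of an element of $\Lt_j$ and an element commuting with $J_j$. In each eigenspace of the latter on $V_j\otimes\C$, the weights of $T_j$ are invariant under the Weyl group of $J_j$. In a Weyl orbit of multiples of single coordinates, $\xi$ is non-zero on a proportion of at least $s_j/b_j$. Hence
\[ \varrho_{V_j}(\xi)\geq s_jw_j\geq s_jw_j^*. \]
On the other hand, writing $s=s_j$ and $D=D_j$, the dimension of the centralizer gives
\[ \varrho_{\Lg_j}(\xi_j)\leq\begin{cases}2Ds-s^2-s&\text{for $\SU D$,}\\ 2Ds-2s^2-2s&\text{for $\SO D$,}\\ 4Ds-2s^2&\text{for $\SP D$.}\end{cases} \]
So $\varrho_{V_j}(\xi)-\varrho_{\Lg_j}(\xi_j)\geq2$. Equality requires that $G_j$ be unitary without double weights, $s_j=1$, $w_j=2D_j$ and $\varrho_{V_j}(\xi)=2D_j$.

Let $G'$ be generated by $T$ and the simple factors that are not big. It acts on $B$, and none of its simple factors acts trivially there, by~(\ref{nolarge}). If $e'$ denotes the excess of $\xi$ for this action, then
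\[ 2\geq e(\xi,x)=e'+\sum_{j=1}^t\big(\varrho_{V_j}(\xi)-\varrho_{\Lg_j}(\xi_j)\big)\geq e'+2t. \]
If $\xi$ does not vanish identically on $B$, this action has boundary. Since $\dim G'_{ss}=o(n)$, Theorem~\ref{estimate} then makes $B$ standard, which is impossible.

So $\xi$ vanishes on $B$. It follows that $G'$ has no simple factor and $e'=0$. As $\xi\neq0$, we have $B\neq M$. Hence $t=1$, and we are in the case of equality above. Writing $D=D_1$ and $b=b_1$, the block $\SU b$ fixes $B$, with normal representation $V_1=\C^b\otimes\C^D$.

Rescale $\xi$ so that $\xi_1$ is the traceless part of $\mathrm{diag}(i,0,\dots,0)$. Extend $\mathfrak{su}(D)\to\Lg$ to a homomorphism $\mathfrak u(D)\to\Lg$ sending this matrix to $\xi$. On $V_1$ we have
\[ \xi=\mathrm{diag}(i,0,\dots,0)\otimes1+1\otimes\zeta,\qquad\zeta\in\mathfrak u(D). \]
Since $\varrho_{V_1}(\xi)=2D$, we must have $\zeta=0$. So $\exp2\pi\xi$ acts trivially on $M$, and the homomorphism integrates to an action of $\U D$. The block $\U b$ fixes $B$, and its normal representation is the sum of $D$ standard ones. Also $2D|I_1|\leq n$. Theorem~\ref{multi}, with $k=d=D$ and $r=1$, shows that $M$ is standard. This contradiction proves Theorem~\ref{main}. \EPf

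\section{Applications}\label{appl}

\textit{Proof of Corollary~\ref{principal}.} If the action is transitive, use (F6). Otherwise it has boundary by (F4), and Theorem~\ref{main} applies. A non-transitive group of dimension at least $n$ has a principal isotropy group of positive dimension, which gives the last statement. \EPf

\medskip

\textit{Proof of Corollary~\ref{killing}.} By Theorem~\ref{main} and Corollary~\ref{principal}, the action of $G$ has no boundary and has trivial principal isotropy group. By Lemma~\ref{ex}(a), every $\xi\neq0$ has excess at least $4$ at each of its zeros. Since $\varrho_\Lg(\xi)=\dim\mathrm{Ad}_G\,\xi$, this is the claim. \EPf

\end{document}
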